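\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\LG}{\mathsf{LG}}
\newcommand{\taut}{\mathsf{taut}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
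\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\codim}{codim}

\title{B\'ezout's theorem for the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
Consider subvarieties of the moduli space $\A_g$ of complex principally polarized abelian varieties whose very general members have endomorphism ring $\zz$. We prove that they have a common point whenever their codimensions add up to at most $\binom{g}{2}$. The common point lies in $\A_g$ itself, and the bound is sharp for every $g\geq 3$. The proof uses two properties of tautological projection: it is multiplicative, and it sends each such subvariety to a strictly positive combination of all Schubert classes.

We also determine exactly which subvarieties, and which intersections of two subvarieties, have nonzero projection. Finally, we prove a theorem of Barth type for holomorphic forms on nonsingular subvarieties of codimension up to about $g^2/4$.
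\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The tautological ring of $\A_g$}
Let $\A_g$ be the moduli stack of principally polarized abelian varieties of dimension $g\geq 2$ over $\cc$, and let $\overline{\A}_g$ be a toroidal compactification. The Chern classes $\lambda_i$ of the Hodge bundle $\E$ generate the tautological rings. By van der Geer \cite{vdG},
$$\R^*(\overline{\A}_g)\cong H^*(\LG_g,\qq)\,,\qquad \R^*(\A_g)\cong \R^*(\overline{\A}_g)/(\lambda_g)\,,$$
where $\LG_g$ is the Lagrangian Grassmannian of $\cc^{2g}$. Although $\A_g$ has dimension $\binom{g+1}{2}$, the ring $\R^*(\A_g)$ satisfies Poincar\'e duality with top degree $\binom g2$.

Canning, Molcho, Oprea, and Pandharipande \cite{CMOP} proved that $\lambda_g$ vanishes on the boundary of $\overline{\A}_g$. Hence the evaluation
$$\epsilon:\CH^{\binom g2}(\A_g)\to\qq\,,\qquad \epsilon(\gamma)=\int_{\overline{\A}_g}\overline\gamma\cdot\lambda_g$$
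does not depend on the extension $\overline\gamma$. Their \emph{tautological projection}
$$\taut:\CH^*(\A_g)\to\R^*(\A_g)$$
is characterized by $\epsilon(\taut(\gamma)\cdot Q)=\epsilon(\gamma\cdot Q)$ for all $Q\in\R^*(\A_g)$. We use the projection to study arbitrary subvarieties of $\A_g$. In several respects, they behave like subvarieties of a projective space of dimension $\binom g2$.

\subsection{B\'ezout's theorem}
For a subgroup $\Gamma\subset\Sp_{2g}(\zz)$ of finite index, let $\A_\Gamma\to\A_g$ be the associated \'etale cover. A \emph{subvariety} is always closed and irreducible. For a subvariety $V\subset\A_\Gamma$, let $\End(V)$ be the endomorphism ring of the abelian variety at a very general point of $V$. Our main result is the following.

\begin{thm}\label{bezout}
Let $V_1,\ldots,V_r\subset\A_\Gamma$ be subvarieties with $\End(V_i)=\zz$ for all $i$.
\begin{enumerate}
\item[\textnormal{(i)}] If
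$$\codim V_1+\ldots+\codim V_r\leq\binom g2\,,$$
then $V_1\cap\ldots\cap V_r$ is not empty.
\item[\textnormal{(ii)}] For every $g\geq3$, the bound is sharp: there are disjoint subvarieties $V_1,V_2\subset\A_g$ with $\End(V_1)=\End(V_2)=\zz$ and $\codim V_1+\codim V_2=\binom g2+1$.
\end{enumerate}
\end{thm}

No assumption is made on the singularities of the $V_i$ or on their behavior at the boundary. Their classes need not be tautological. Here are three special cases, for a subvariety $V\subset\A_g$ with $\End(V)=\zz$.

\vspace{4pt}
\noindent $\bullet$ If $\codim V\leq 2g-3$, then $V$ contains the Jacobian of a curve of compact type.

\noindent $\bullet$ If $\codim V\leq g-1$, then $V$ contains the Jacobian of a hyperelliptic curve of compact type.

\noindent $\bullet$ If $2\codim V\leq\binom g2$, then $V$ meets every component of every Hecke translate of $V$, and the preimage of $V$ in every $\A_\Gamma$ is connected.
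\vspace{4pt}

B\'ezout theorems are familiar for spaces with a transitive group action, such as projective spaces and simple abelian varieties, see \cite{DM}. On $\A_g$, no group is available to move cycles, the curvature is nonpositive, and intersections can escape to the boundary. The closest earlier results concern \emph{likely intersections} \cite{ES,KU}. They show that a sufficiently generic subvariety meets \emph{some} Hecke translate of a special subvariety of complementary dimension. Grushevsky, Mondello, Salvati Manni, and Tsimerman \cite{GMST} used this method to find the maximal dimension of a compact subvariety of $\A_g$. The method is local and does not decide whether two given subvarieties meet.

\subsection{Multiplicativity and positivity}
On $\A_\Gamma$, we define $\taut$ by pushing forward to $\A_g$ and dividing by the degree of the cover. Theorem \ref{bezout}(i) follows from two properties of $\taut$. The first supplies the global information which the local method lacks.

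\begin{prop}\label{hom}
The projection $\taut:\CH^*(\A_\Gamma)\to\R^*(\A_g)$ is a ring homomorphism.
\end{prop}

For $\A_g$, this property was introduced by Iribar L\'opez \cite{IL} and conjectured in general in \cite{CDF}. Both papers verify it for particular pairs of cycles. We will need a version for cohomology classes, which is proven in Section \ref{s3}.

To state the second property, we recall some Schubert calculus \cite{Pr}. The Schubert classes $\sigma_\mu\in H^{2|\mu|}(\LG_g)$ are indexed by the strict partitions $\mu$ with parts at most $g$. We have
$$\sigma_k=\lambda_k\,,\qquad \sigma_{(g,\nu)}=\lambda_g\sigma_\nu\,.$$
So the $\sigma_\mu$ with parts at most $g-1$ form a basis of $\R^*(\A_g)$. For a subvariety $V\subset \A_\Gamma$, write
$$\taut([V])=\sum_\mu a_\mu(V)\,\sigma_\mu\,,$$
where $\mu$ runs over the strict partitions of $\codim V$ with parts at most $g-1$.

\begin{thm}\label{pos}
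For every $V$ and $\mu$, we have $a_\mu(V)\geq0$. If $\End(V)=\zz$, then $a_\mu(V)>0$ for every $\mu$.
\end{thm}

In particular, the projection of the Torelli cycle has positive Schubert coefficients in every genus. For example, Faber's genus $6$ calculation \cite{Fa}, as recorded in \cite{CDF}, becomes
$$\taut([\mathcal J_6])=768\lambda_1\lambda_2\lambda_3-2304\lambda_2\lambda_4+\tfrac{948096}{691}\lambda_1\lambda_5
=768\,\sigma_{3,2,1}+2304\,\sigma_{4,2}+\tfrac{948096}{691}\,\sigma_{5,1}\,.$$

\subsection{Subvarieties with endomorphisms}
Some hypothesis on endomorphisms is needed in Theorem \ref{bezout}. For instance, the classes of the product loci of \cite{CMOP} have projections of square zero. We can say exactly when the projection detects an intersection.

\begin{definition}\label{nondeg}
A subvariety $W\subset\A_\Gamma$ with very general member $A$ is \emph{nondegenerate} if both of the following conditions hold:
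\begin{enumerate}
\item[(a)] $\End(A)\otimes\qq$ is a product of totally real fields $F_1\times\ldots\times F_k$, and the Hodge group of $A$ is the full centralizer $\prod_i\Res_{F_i/\qq}\Sp_{2m_i}$.
\item[(b)] Every abelian subvariety $B\subset A$ depends on at least $\dim B$ moduli along $W$.
\end{enumerate}
\end{definition}

Condition (a) says that, up to isogeny, the smallest special subvariety containing $W$ is a product of loci of abelian varieties with real multiplication. The fields $F_i$ may equal $\qq$.

\begin{thm}\label{crit}
Let $V,W\subset\A_\Gamma$ be subvarieties.
\begin{enumerate}
\item[\textnormal{(i)}] We have $\taut([W])\neq0$ if and only if $W$ is nondegenerate.
\item[\textnormal{(ii)}] If $\End(W)\neq\zz$, then $\taut([W])$ is divisible by $\lambda_{g-1}$.
\item[\textnormal{(iii)}] We have $\taut([V]\cdot[W])\neq0$ if and only if $\codim V+\codim W\leq\binom g2$, both subvarieties are nondegenerate, and at least one has endomorphism ring $\zz$. In this case, $V$ and $W$ meet.
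\end{enumerate}
\end{thm}

In characteristic $p$, a positive multiple of $\lambda_k$ is the class of the locus of $p$-rank at most $g-k$, see \cite{vdG}. For $k=g\geq3$, Keel and Sadun \cite{KS} showed that this complete locus has no counterpart over $\cc$. The intermediate $p$-rank loci have no counterpart either.

\begin{cor}\label{noneff}
For $3\leq k\leq g-2$, no positive multiple of $\lambda_k$ is the class of an effective cycle on $\A_g$ over $\cc$, or even the tautological projection of such a class.
\end{cor}

\subsection{Holomorphic forms}
By Barth's theorem \cite{Ba}, a nonsingular subvariety of codimension $c$ in $\mathbb P^n$ has no holomorphic $p$-forms for $0<p\leq n-2c$. For small $p$, the same range holds in our setting with $n=\binom g2$.

\begin{thm}\label{barth}
Let $\Gamma$ be torsion-free. Let $V\subset\A_\Gamma$ be a nonsingular subvariety of codimension $c$ with $\End(V)=\zz$, and let $\overline V$ be a nonsingular projective compactification. Then
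$$H^0(\overline V,\Omega^p)=0\qquad\text{for}\quad 0<p\leq\min\left\{\binom g2-2c\,,\ \frac g7\right\}.$$
\end{thm}

We leave two questions open.

\vspace{6pt}
\noindent{\bf Question A.} {\em Let $\End(V)=\End(W)=\zz$ and $\dim V+\dim W\geq\dim\A_g$. Must the closures of $V$ and $W$ meet in the Satake compactification?}

\vspace{6pt}
\noindent{\bf Question B.} {\em In the range of Theorem \ref{barth}, is all of $H^p(V,\qq)$ tautological?}

\section{Invariant forms}\label{s2}

\subsection{Overview}
We represent tautological classes by invariant differential forms and record their pointwise properties. Keel and Sadun \cite{KS} studied the Chern forms of $\E$ on subvarieties in the same spirit.

Passing to a finite \'etale cover does not affect the assertions of Theorems \ref{bezout}(i), \ref{pos}, and \ref{crit} or of Proposition \ref{hom}. We therefore assume that $\Gamma$ is torsion-free and write
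$$X=\A_\Gamma=\Gamma\backslash\HH_g\,,$$
where $\HH_g\subset\LG_g$ is the Siegel space. A point $\tau\in\HH_g$ is a Lagrangian subspace $F\subset\cc^{2g}$, which is also the fiber of $\E$ at $\tau$. The stabilizer $K$ of $\tau$ in $G=\Sp_{2g}(\rr)$ is the unitary group of $F$, and
$$T_\tau^*=\Sym^2F\,.$$

\subsection{The Lagrangian Grassmannian}
Let $U\subset\Sp_{2g}(\cc)$ be the compact form which preserves the Hodge metric at $\tau$. The $G$-invariant forms on $\HH_g$ and the $U$-invariant forms on $\LG_g$ are both determined by their values at $\tau$, which are the $K$-invariant covectors. So the ring of invariant forms on $\HH_g$ is
$$H^*(\LG_g,\cc)=\R^*(\overline\A_g)\otimes\cc\,.$$
Under this identification, $\lambda_i$ is the Chern form of the Hodge metric on $\E$. We use the same symbol for a class and its invariant form. The form $\lambda_1$ defines a complete K\"ahler metric on $X$, and invariant forms are bounded for this metric.

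The following lemma is standard integral geometry. For Schubert varieties, the formula goes back to Kostant \cite{Kos}.

\begin{lem}\label{kin}
Let $Z\subset\LG_g$ be a subvariety of codimension $k$. The value at $\tau$ of the invariant form $[Z]$ is an integral, with respect to a positive measure, of forms
$$i^{k^2}\xi\wedge\overline\xi\,,\qquad \xi\in\Lambda^kT^*_\tau\ \text{decomposable}.$$
The restriction of $[Z]$ to a complex subspace $T\subset T_\tau$ is nonzero if and only if there is an $h\in\Sp_{2g}(\cc)$ with $\tau\in hZ^{\reg}$ and $T+T_\tau(hZ)=T_\tau$.
\end{lem}

\begin{proof}
The average over $u\in U$ of the currents of integration along $uZ$ is invariant and is cohomologous to $Z$. It is therefore the form $[Z]$. Push forward the product of Haar measure and volume along
$$(u,z)\mapsto u\,T_zZ\,,\qquad (u,z)\in U\times Z^\reg\,.$$
The result is a finite $U$-invariant measure on the Grassmann bundle of tangent planes of codimension $k$. It disintegrates into the volume of $\LG_g$ and a $K$-invariant measure $m$ on the planes $\Pi\subset T_\tau$. Thus
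$$[Z]_\tau=\int i^{k^2}\xi_\Pi\wedge\overline{\xi_\Pi}\ dm(\Pi)\,,$$
where $\xi_\Pi$ is a normalized generator of the top exterior power of the annihilator of $\Pi$. The support of $m$ is the closure of the set of planes $T_\tau(uZ)$ with $\tau\in uZ^\reg$. Since $\xi_\Pi|_T\neq0$ exactly when $T+\Pi=T_\tau$, we obtain the criterion with $h\in U$.

Every $h\in\Sp_{2g}(\cc)$ is a product $qu$, where $u\in U$ and $q$ fixes $\tau$. The element $q$ acts on $T_\tau$ through $\GL(F)$, in which $K$ is Zariski dense. If $T$ is transverse to $q\,T_\tau(uZ)$, then $T$ is also transverse to a $K$-translate of $T_\tau(uZ)$.
\end{proof}

The class $\lambda_g$ is represented by $Z_v=\{F: v\in F\}$ for any $v\neq0$. The conormal space of $Z_v$ at $F$ is $v\cdot F\subset\Sym^2F$. Let $e_1,\ldots,e_g$ be a basis of $F$, and set
$$\xi_v=ve_1\wedge\ldots\wedge ve_g\in\Lambda^gT^*_\tau\,.$$
Up to a positive constant, we then have
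\begin{equation}\label{top}
\lambda_g=\int_{v\in F,\ |v|=1}i^{g^2}\,\xi_v\wedge\overline{\xi_v}\ dv\,.
\end{equation}

\begin{lem}\label{central}
Let $x$ be a nonzero element of $\mathfrak{gl}(F)$, and let $T^x\subset T_\tau$ be the subspace annihilated by $x$. Then $\lambda_g|_{T^x}=0$.
\end{lem}

\begin{proof}
If $xv\neq0$, then $x(v^2)=2v\cdot xv$ is a nonzero covector in $v\cdot F$ which vanishes on $T^x$. Hence $\xi_v|_{T^x}=0$ for almost all $v$, and \eqref{top} gives the result.
\end{proof}

\subsection{Integration}
For a subvariety $V\subset X$ and an invariant form $P$ of complex degree $\dim V$, the integral over $V$ converges and computes the degree on the closure in a toroidal compactification:
\begin{equation}\label{cw}
\int_VP=\deg\big(P\cap[\overline V]\big)\,,
\end{equation}
see \cite{Mu} and \cite[Section 5]{Kol}. In particular, $V$ has finite volume. We also use Gaffney's form of Stokes' theorem.

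\begin{lem}\label{stokes}
Let $V$ be a closed analytic subvariety of a complete Hermitian manifold $Y$. If $\psi$ is a smooth form on $Y$ with $|\psi|$ and $|d\psi|$ integrable over $V$, then $\int_Vd\psi=0$.
\end{lem}

\begin{proof}
By completeness, there are smooth compactly supported functions $0\leq\chi_n\leq1$ with $\chi_n\to1$ pointwise and $|d\chi_n|\to0$ uniformly. Let $n\to\infty$ in the equality $\int_Vd(\chi_n\psi)=0$.
\end{proof}

\section{The top Chern form of the Hodge bundle}\label{s3}

\subsection{Overview}
We show that the form $\lambda_g$ annihilates the non-invariant part of every square integrable harmonic form. To apply this to intersection numbers, we need a version of the boundary vanishing of \cite{CMOP} with control at infinity. On compact Shimura varieties, the invariant parts of cycle classes and their products with harmonic forms were studied by Venkataramana \cite{Ve}.

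\subsection{A compactly supported representative}
The following construction is modeled on the parabolic connections of Goresky and Pardon \cite{GP}.

\begin{prop}\label{kappa}
There are a closed compactly supported form $\kappa$ and a smooth bounded form $\phi$ on $X$ satisfying
$$\lambda_g-\kappa=d\phi\,.$$
\end{prop}

\begin{proof}
Over $\HH_g$, the bundle $\E^\vee$ is the trivial real bundle $\rr^{2g}$ with a varying complex structure $J_\tau$ and Hodge norm $|\cdot|_\tau$. Let $\nabla$ be its Chern connection.

If $L\subset\rr^{2g}$ is isotropic, then $L\cap J_\tau L=0$. So $L+J_\tau L\cong L\otimes\cc$ is a trivial complex subbundle of $\E^\vee$. Let $\nabla^L$ be the sum of the trivial connection on this subbundle and the projection of $\nabla$ to the orthogonal complement. The vectors of $L$ are parallel for $\nabla^L$. The tensor
$$A_L=\nabla^L-\nabla$$
depends smoothly and $G$-equivariantly on the pair $(L,\tau)$. The isotropic Grassmannians are compact, and $G$ is transitive on $\HH_g$. Hence $A_L$ and its covariant derivative are bounded uniformly in $L$.

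For $\tau'\in\HH_g$, let $L(\tau')$ be the span of the vectors $v\in\zz^{2g}$ with $|v|_{\tau'}<1$. The symplectic pairing of two such vectors is an integer of absolute value less than $1$, so $L(\tau')$ is isotropic. Choose a smooth $G$-invariant function $k(\tau,\tau')\geq0$ with $\int k(\tau,\tau')\,d\tau'=1$. We take the support so close to the diagonal that $|\cdot|_{\tau'}\leq2|\cdot|_\tau$ on it. Define
$$A(\tau)=\int_{\HH_g}k(\tau,\tau')\,A_{L(\tau')}(\tau)\,d\tau'\,,\qquad \nabla'=\nabla+A\,.$$
Then $A$ is smooth and $\Gamma$-invariant, and both $A$ and its covariant derivative are bounded.

Let $\kappa=(-1)^gc_g(\nabla')$. The Chern--Simons formula gives $\lambda_g-\kappa=d\phi$, where $\phi$ is a universal polynomial in $A$, the covariant derivative of $A$, and the curvature of $\nabla$. So $\phi$ is bounded.

Finally, let $v\in\zz^{2g}$ be nonzero. On the open set where $|v|_\tau<\frac12$, we have $v\in L(\tau')$ whenever $k(\tau,\tau')\neq0$. Thus $\nabla'v=0$ on this set. The curvature of $\nabla'$ annihilates $v$ there, so its determinant vanishes. The complement of the union of these open sets is compact modulo $\Gamma$ by Mahler's criterion.
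\end{proof}

\subsection{Harmonic forms}
Let $\pp=T_\tau\oplus\overline{T_\tau}$, and let $\mathfrak t$ be a Cartan subalgebra of the Lie algebra of $K$. We use two results from representation theory.

\vspace{4pt}
\noindent $\bullet$ The space of $L^2$ harmonic forms on $X$ is a finite orthogonal sum of spaces $\Hom_K(\Lambda^*\pp,\pi)$, where the $\pi\subset L^2(\Gamma\backslash G)$ are irreducible and are annihilated by the Casimir operator \cite{BG}. The trivial representation contributes the invariant forms.

\noindent $\bullet$ Let $\pi$ be a nontrivial representation which contributes. By Vogan and Zuckerman \cite[Sections 2--4]{VZ}, exactly one $K$-type occurs in both $\pi$ and $\Lambda^*\pp$. For some nonzero $x\in i\mathfrak t$, the sum of the weights of $\pp$ which are positive on $x$ is an extremal weight of this $K$-type.

\begin{prop}\label{kill}
If $\eta$ is an $L^2$ harmonic form on $X$ orthogonal to the invariant forms, then
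$$\lambda_g\wedge\eta=0\,.$$
\end{prop}

\begin{proof}
We may assume that $\eta$ belongs to one nontrivial $\pi$. Decompose
$$\pp^*=\pp^*_-\oplus\pp^*_0\oplus\pp^*_+$$
by the signs of the eigenvalues of $x$. The lowest eigenspace of $x$ on $\Lambda^*\pp^*$ is
$$N=\Lambda^{\mathrm{top}}\pp^*_-\otimes\Lambda^*\pp^*_0\,.$$
Viewed as a function on $\Gamma\backslash G$, the form $\eta$ takes values in the isotypic component of $\Lambda^*\pp^*$ dual to the $K$-type above. The sum of the weights of $\pp^*_-$ is an extremal weight of this component. The component is therefore contained in the span of the $K$-translates of $N$. Since $\lambda_g$ is $K$-invariant, it suffices to prove $\lambda_g\wedge N=0$.

Expand $\lambda_g$ in monomials in eigenvectors of $x$. Every monomial has total eigenvalue $0$, so it either lies in $\Lambda^*\pp^*_0$ or has a factor in $\pp^*_-$. Monomials of the second kind annihilate $N$. The sum of those of the first kind is $\lambda_g|_{T^x}$, which vanishes by Lemma \ref{central}.
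\end{proof}

\subsection{Proof of Proposition \ref{hom}}
Let $\delta$ be the degree of $X\to\A_g$. For $a\in H^*(X,\cc)$, define
$$\epsilon_X(a)=\frac1\delta\int_X\kappa\wedge a\,.$$
If $V\subset X$ has dimension $g$, then $\int_V\kappa=\int_V\lambda_g$ by Lemma \ref{stokes}. By \eqref{cw}, the value of $\epsilon_X$ on an algebraic class is $1/\delta$ times the value of $\epsilon$ on its pushforward. We can therefore extend $\taut$ to $H^*(X,\cc)$ by the rule
$$\epsilon(\taut(a)\cdot Q)=\epsilon_X(a\cdot Q)\qquad\text{for all } Q\in\R^*(\A_g)\,.$$
Classes of odd degree have projection $0$.

Call a class on $X$ \emph{pure} if it extends to a nonsingular projective compactification $\overline X$. Pure classes form a subring which contains the algebraic classes. Proposition \ref{hom} is a special case of the following result.

\begin{prop}\label{pure}
If $a,b\in H^*(X,\cc)$ are pure, then $\taut(a\cdot b)=\taut(a)\cdot\taut(b)$.
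\end{prop}

\begin{proof}
Choose $\overline X$ dominating the Satake compactification $X^*$. By the decomposition theorem \cite{BBD}, every pure class is the restriction of a class in the intersection cohomology of $X^*$. By the theorem of Looijenga \cite{Lo} and Saper--Stern \cite{SS}, the latter is the $L^2$ cohomology of $X$, compatibly with restriction to $X$. As the $L^2$ cohomology is finite dimensional, its classes have harmonic representatives. So we can represent $a$ and $b$ by closed $L^2$ forms
$$\alpha=P+\eta\,,\qquad\beta=P'+\eta'\,,$$
where $P,P'$ are invariant and $\eta,\eta'$ are as in Proposition \ref{kill}.

Let $Q$ be an invariant form. Since $\phi$ and $d\phi$ are bounded, the form $\phi\wedge\alpha\wedge\beta\wedge Q$ and its differential are integrable. Lemma \ref{stokes} and Proposition \ref{kill} yield
$$\int_X\kappa\wedge\alpha\wedge\beta\wedge Q=\int_X\lambda_g\wedge\alpha\wedge\beta\wedge Q=\int_X\lambda_g\wedge P\wedge P'\wedge Q\,.$$
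Hence $\taut(ab)=PP'$ in $\R^*(\A_g)\otimes\cc$. Setting $b=1$ or $a=1$ gives $\taut(a)=P$ and $\taut(b)=P'$.
\end{proof}

\section{Positivity and intersections}\label{s4}

\subsection{Hodge groups}
Let $W\subset X$ be a subvariety, and let $\tau$ lie over a very general point of $W$. Let $M\subset\Sp_{2g}$ be the Hodge group at $\tau$, with Lie algebra $\mm$, and let $H=\qq^{2g}$. Then $\End(W)\otimes\qq$ is the commutant of $M$ in $\End(H)$. The subvariety $W$ lies in the image of the domain $D=M(\rr)^+\tau$. We call $W$ \emph{Hodge generic} if $M=\Sp_{2g}$.

The Hodge decomposition is given by an element $z\in\mm_\cc$ which acts on $H_\cc$ with eigenvalues $\pm\frac12$. The dimension of $D$ is the dimension of the $1$-eigenspace of $\operatorname{ad}z$ on $\mm_\cc$.

\begin{lem}\label{small}
Let $\mathfrak s\subsetneq\mathfrak{sp}_{2m}(\cc)$ be a simple Lie algebra acting irreducibly on $\cc^{2m}$. Let $z\in\mathfrak s$ be semisimple with eigenvalues $\pm\frac12$. Then the $1$-eigenspace of $\operatorname{ad}z$ on $\mathfrak s$ has dimension less than $m$.
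\end{lem}

\begin{proof}
By Satake's classification \cite[Section 1.3]{De}, every possibility occurs in the following table. The last column is the dimension of the eigenspace.
$$\begin{array}{l|l|c|c}
\mathfrak s&\text{representation}&m&\text{dimension}\\ \hline
\mathfrak{sl}_{2k},\ k\geq3&\Lambda^k\cc^{2k}&\frac12\binom{2k}{k}&2k-1\\
\mathfrak{so}_{2k+1},\ k\geq5&\text{spin}&2^{k-1}&2k-1\\
\mathfrak{so}_{2k},\ k\geq6&\text{half-spin}&2^{k-2}&2k-2
\end{array}$$
The inequality holds in each row.
\end{proof}

\begin{lem}\label{generic}
If $\End(W)=\zz$ and $\dim W\geq g$, then $W$ is Hodge generic.
\end{lem}

\begin{proof}
The representation $H_\cc$ is irreducible and symplectic, so $\mm$ is semisimple and
$$H_\cc=H_1\otimes\ldots\otimes H_s\,,$$
with one self-dual factor for each simple ideal of $\mm_\cc$. Since $z$ has only two eigenvalues, it lies in a single simple ideal. By the minimality of the Hodge group, all the simple ideals are Galois conjugates of this one. So the $H_j$ have a common dimension $2m$. If $s\geq2$, then
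$$\dim D\leq\binom{m+1}2<2m^2\leq g\,,$$
contrary to the hypothesis. Thus $s=1$, and Lemma \ref{small} gives $M=\Sp_{2g}$.
\end{proof}

\subsection{Transversality}
We use the Ax--Schanuel theorem of Mok, Pila, and Tsimerman \cite[Theorem 1.1]{MPT} in the following form.

\vspace{4pt}
\noindent $\bullet$ Let $q:D\to S$ be the uniformization of a connected Shimura variety, and let $\check D$ be the compact dual. Let $V\subset S$ and $Z\subset\check D$ be subvarieties. If an analytic component $C$ of $q^{-1}(V)\cap Z$ satisfies
$$\dim C>\dim V-\codim Z\,,$$
then $q(C)$ lies in a proper weakly special subvariety of $S$.
\vspace{4pt}

A weakly special subvariety through a Hodge generic point of $S$ is the image of $D_1\times\{\mathrm{pt}\}$, where $D=D_1\times D_2$ comes from a splitting of the adjoint group over $\qq$, see \cite{Mo}. For $S=X$, it is a point or all of $X$.

The proof of the next result is the argument used for special subvarieties in \cite{ES,GMST,KU}, applied to an arbitrary subvariety of $\LG_g$. The case of the class $\lambda_g$ is closely related to \cite{ACZ}.

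\begin{prop}\label{trans}
Let $V\subset X$ be Hodge generic, and let $Z\subset\LG_g$ be a subvariety of codimension $k\leq\dim V$. Then the invariant form $[Z]$ is not identically zero on $V^\reg$.
\end{prop}

\begin{proof}
Let $\widetilde V\subset\HH_g$ be the preimage of $V^\reg$. The incidence set
$$I=\{(\tau,h)\in\widetilde V\times\Sp_{2g}(\cc):\ \tau\in hZ^\reg\}$$
is a complex manifold of dimension $\dim V-k+\dim\Sp_{2g}$. The projection $I\to\Sp_{2g}(\cc)$ is a submersion at $(\tau,h)$ exactly when $\widetilde V$ and $hZ$ are transverse at $\tau$.

Suppose $[Z]$ vanishes on $V^\reg$. By Lemma \ref{kin}, the projection is nowhere a submersion. By semicontinuity, its fibers have dimension greater than $\dim V-k$ at every point of $I$. Choose a Hodge generic point $\tau\in\widetilde V$ and an element $h$ with $\tau\in hZ^\reg$. We obtain a component $C$ of $q^{-1}(V)\cap hZ$ through $\tau$ with
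$$\dim C>\dim V-k\geq0\,.$$
By Ax--Schanuel, a proper weakly special subvariety of positive dimension passes through $q(\tau)$. This is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{pos}}
By \cite{vdG}, there is a constant $\gamma_g>0$ with
\begin{equation}\label{prop}
\epsilon(P)=\gamma_g\int_{\LG_g}\lambda_gP\qquad\text{for all }P\in\R^*(\A_g)\,.
\end{equation}
Let $\mu$ be a strict partition of $\codim V$ with parts at most $g-1$, and let $\nu$ consist of the remaining elements of $\{1,\ldots,g-1\}$. On $\LG_g$, the Schubert class dual to $\sigma_\mu$ is $\sigma_{(g,\nu)}=\lambda_g\sigma_\nu$. Therefore
$$a_\mu(V)=\frac1{\delta\gamma_g}\int_V\sigma_{(g,\nu)}\,.$$
The integrand is nonnegative by Lemma \ref{kin}.

The existence of $\mu$ forces $\dim V\geq g$. If $\End(V)=\zz$, then $V$ is Hodge generic by Lemma \ref{generic}. The integrand is then positive on a nonempty open set by Proposition \ref{trans}. \qed

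\subsection{Proof of Theorem \ref{bezout}(i)}\label{pfb}
Call a homogeneous class in $\R^*(\A_g)$ \emph{nonnegative} if its Schubert coefficients are nonnegative. Products of nonnegative classes are nonnegative.

Let $V$ have codimension $c$ and satisfy $\End(V)=\zz$. Let $Q\in\R^{c'}(\A_g)$ be nonzero and nonnegative, with $c+c'\leq\binom g2$. We claim
\begin{equation}\label{nonzero}
\taut([V])\cdot Q\neq0\,.
\end{equation}
By Theorem \ref{pos}, the class $\taut([V])-t\lambda_1^c$ is nonnegative for some $t>0$. For $k=\binom g2-c-c'$, formula \eqref{prop} gives
$$\epsilon\big(\taut([V])\,Q\,\lambda_1^k\big)\ \geq\ t\gamma_g\int_{\LG_g}\lambda_gQ\,\lambda_1^{c+k}\,.$$
The right side is positive, since $\lambda_gQ$ is a nonzero effective class and $\lambda_1$ is ample on $\LG_g$. This proves \eqref{nonzero}.

By Proposition \ref{hom} and repeated use of \eqref{nonzero},
$$\taut([V_1]\cdots[V_r])=\taut([V_1])\cdots\taut([V_r])\neq0\,.$$
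The product $[V_1]\cdots[V_r]$ is supported on $V_1\cap\ldots\cap V_r$, so the intersection is not empty. \qed

\subsection{Proof of Theorem \ref{bezout}(ii)}
Let $V_1\subset\A_g$ be the closure of the locus of hyperelliptic Jacobians. Then $\End(V_1)=\zz$ and
$$\dim V_1=2g-1\,,\qquad\codim V_1=\binom g2-(g-1)\,.$$
Since $g\geq3$, we can choose a point $y\in\A_g\smallsetminus V_1$ with endomorphism ring $\zz$. We will construct $g$ modular forms which vanish at $y$ and have no common zero on $V_1$.

For a partition $\mathbf h=(h_1,\ldots,h_\ell)$ of $g$, let $S_{\mathbf h}$ be the locus of products of Jacobians of nonsingular hyperelliptic or elliptic curves of genera $h_1,\ldots,h_\ell$. These loci cover $V_1$. The closure $\overline S_{\mathbf h}$ in the Satake compactification is the image of $\prod_i\overline{\mathcal H}_{h_i}$. Here $\overline{\mathcal H}_h$ is the moduli space of stable hyperelliptic curves, and $\overline{\mathcal H}_1=\overline\M_{1,1}$. A point of $\overline S_{\mathbf h}\smallsetminus S_{\mathbf h}$ either lies in the Satake boundary or has more than $\ell$ indecomposable factors. Hence
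\begin{equation}\label{disj}
S_{\mathbf h}\cap\overline S_{\mathbf h'}=\emptyset\qquad\text{for distinct }\mathbf h,\mathbf h'\text{ of the same length.}
\end{equation}

Exactly $\binom{2h+1}{h}$ theta constants are nonzero on a hyperelliptic Jacobian of dimension $h$, see \cite{Mu2}. So exactly $n=\prod_i\binom{2h_i+1}{h_i}$ are nonzero at each point of $S_{\mathbf h}$. Let $f_{\mathbf h}$ be the $n^{\text{th}}$ elementary symmetric function of the eighth powers of the theta constants. It is a modular form for $\Sp_{2g}(\zz)$ without zeros on $S_{\mathbf h}$.

The pullback of $f_{\mathbf h}$ to $\prod_i\overline{\mathcal H}_{h_i}$ is a product of sections of positive powers of $\det\E$ on the factors, each without zeros in the interior. On $\overline{\mathcal H}_h$, the boundary divisor classes are independent, and $\lambda_1$ is a combination of all of them with positive coefficients \cite[Section 4]{CH}. So each of these sections vanishes on the entire boundary. We conclude that $f_{\mathbf h}$ vanishes on $\overline S_{\mathbf h}\smallsetminus S_{\mathbf h}$.

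Let $Y_{\mathbf h}$ be the union of $\{y\}$ and the $\overline S_{\mathbf h'}$ for the other partitions $\mathbf h'$ of length $\ell$. By \eqref{disj}, the form $f_{\mathbf h}$ vanishes on $\overline S_{\mathbf h}\cap Y_{\mathbf h}$. By the Nullstellensatz, a power of $f_{\mathbf h}$ lies in the sum of the homogeneous ideals of $\overline S_{\mathbf h}$ and $Y_{\mathbf h}$. We thus find a modular form which vanishes on $Y_{\mathbf h}$ and has no zeros on $S_{\mathbf h}$. Raise these forms to a common weight, and let $\Phi_\ell$ be their sum over the partitions of length $\ell$.

The forms $\Phi_1,\ldots,\Phi_g$ vanish at $y$ and have no common zero on $V_1$. Let $V_2$ be a component through $y$ of their zero locus in $\A_g$. Then $V_1\cap V_2=\emptyset$ and $\codim V_2\leq g$. Moreover, $\End(V_2)=\zz$, since endomorphisms specialize injectively to $y$. Part (i) forces $\codim V_2=g$. \qed

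\subsection{Proof of Theorem \ref{crit}}
Let $d=\dim W$. Since the class $\taut([W])$ is nonnegative, it is nonzero exactly when $d\geq g$ and $\int_W\lambda_g\lambda_1^{d-g}>0$. By \eqref{top},
\begin{equation}\label{formcrit}
\taut([W])\neq0\quad\Longleftrightarrow\quad\text{the form }\lambda_g\text{ is not identically zero on }W^\reg\,.
\end{equation}

\vspace{4pt}
\noindent{\em Necessity in} (i). Suppose $\lambda_g$ is nonzero on $W^\reg$. An abelian subvariety $B$ of the very general member locally splits off an orthogonal summand of $\E$ along $W$. So $\lambda_g$ is divisible by the top Chern form of the Hodge bundle of $B$, which is pulled back by the period map of $B$. Condition (b) of Definition \ref{nondeg} follows.

The form $\lambda_g$ is nonzero on $T_\tau D$. By Lemma \ref{central}, no nonzero element of the Lie algebra of $K$ annihilates $T_\tau D$. We draw two conclusions.

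\vspace{4pt}
\noindent $\bullet$ No nonzero element of $\End(W)\otimes\rr$ is skew for the Rosati involution. So the involution is trivial, $\End(W)\otimes\qq$ is a product of totally real fields $F_i$, and $\mm$ is semisimple.

\noindent $\bullet$ The Lie algebra $\mm_\rr$ has no compact ideal. So $z$ has a nonzero component in every simple ideal of $\mm_\cc$.
\vspace{4pt}

Decompose $H_\rr=\bigoplus_\rho H_\rho$ over the real embeddings $\rho$ of the fields $F_i$. The $H_\rho$ are symplectic, absolutely irreducible, and pairwise non-isomorphic. As $z$ has only two eigenvalues, exactly one simple ideal acts on each $H_\rho$.

Let $B_i$ be the simple factor with endomorphism algebra $F_i$. Suppose $\mm_\rr\to\mathfrak{sp}(H_\rho)$ is not surjective for one embedding $\rho$ of $F_i$. By Galois conjugation, it is not surjective for any embedding of $F_i$. Lemma \ref{small} then shows that $B_i$ has fewer than $\dim B_i$ moduli, contrary to (b). So all these maps are surjective. A symplectic Lie algebra has only one irreducible representation of the standard dimension, so distinct $\rho$ correspond to distinct ideals. Hence $\mm_\rr=\bigoplus_\rho\mathfrak{sp}(H_\rho)$, which is condition (a).

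\vspace{4pt}
\noindent{\em Sufficiency in} (i). Let $W$ be nondegenerate. After a finite cover, $W$ is a Hodge generic subvariety of a product $S=\prod_iS_i$, where $S_i$ is a Shimura variety for the $\qq$-simple group $\Res_{F_i/\qq}\Sp_{2m_i}$. For a set $J$ of indices, let
$$S_J=\prod_{i\in J}S_i\,,\qquad g_J=\sum_{i\in J}\dim B_i\,,$$
and let $d_J$ be the dimension of the image of $W$ in $S_J$. Condition (b) says $d_J\geq g_J$.

The compact dual is $\check D=\prod_\rho\LG(H_\rho\otimes\cc)$. If all components of $v=(v_\rho)$ are nonzero, then $Z_v$ meets $\check D$ transversally in
$$Z=\prod_\rho Z_{v_\rho}\,,$$
which has codimension $g$ in $\check D$. Suppose $\lambda_g$ vanishes on $W^\reg$. By Lemma \ref{kin}, the preimage of $W^\reg$ in $D$ is nowhere transverse to an $M(\cc)$-translate of $Z$. Choose $v$ with $\tau\in Z$. As in the proof of Proposition \ref{trans}, there is a component $C$ of $q^{-1}(W)\cap Z$ through $\tau$ with
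$$\dim C>d-g\geq0\,.$$

Let $J$ be the set of $i$ for which $C\to S_i$ is not constant, and let $J'$ be its complement. Then $q(C)$ lies in a fiber $S_J\times\{\mathrm{pt}\}$, and it lies in no proper weakly special subvariety of this fiber. Since $\tau$ is very general, $W$ meets the fiber in dimension $d-d_{J'}$. Ax--Schanuel for $S_J$ gives
$$\dim C\leq d-d_{J'}-g_J\leq d-g_{J'}-g_J=d-g\,,$$
a contradiction. By \eqref{formcrit}, we have $\taut([W])\neq0$.

\vspace{4pt}
\noindent{\em Proof of} (ii). By (i), we may assume that $W$ is nondegenerate. Since $\End(W)\neq\zz$, there are at least two summands $H_\rho$. Over $D$, the bundle $\E$ is then an orthogonal sum $\E'\oplus\E''$ of pullbacks of the Hodge bundles of $\HH_a$ and $\HH_b$, with $a,b>0$. The Chern forms satisfy $(\lambda'_a)^2=(\lambda''_b)^2=0$. So, on $W$,
$$\lambda_g\lambda_{g-1}=\lambda'_a\lambda''_b\,(\lambda'_a\lambda''_{b-1}+\lambda'_{a-1}\lambda''_b)=0\,.$$
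Hence $\lambda_{g-1}\cdot\taut([W])=0$. The annihilator of $\lambda_{g-1}$ in $\R^*(\A_g)$ is the ideal $(\lambda_{g-1})$, see \cite[Section 3.4]{CMOP}.

\vspace{4pt}
\noindent{\em Proof of} (iii). By Proposition \ref{hom}, the projection equals $\taut([V])\cdot\taut([W])$. The conditions are sufficient by (i) and \eqref{nonzero}. They are necessary by (i), (ii), the relation $\lambda_{g-1}^2=0$ in $\R^*(\A_g)$, and the vanishing of $\R^*(\A_g)$ above degree $\binom g2$. \qed

\subsection{Proof of Corollary \ref{noneff}}
Consider an effective cycle of codimension $k\leq g-2$ with nonzero projection. By Theorem \ref{crit}(ii), some component has endomorphism ring $\zz$. For $k\geq3$, Theorem \ref{pos} then shows that $\sigma_{k-1,1}$ has positive coefficient in the projection. So the projection is not a multiple of $\lambda_k=\sigma_k$. \qed

\section{Holomorphic forms on subvarieties}\label{s5}

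\subsection{Overview}
As in Hartshorne's proof \cite{Ha} of Barth's theorem, we start from the self-intersection formula. Together with multiplicativity and positivity, it yields a pointwise constraint on holomorphic forms. Transversality then shows that the constraint has no nonzero solutions of small degree.

Let $\iota:V\to X$ be as in Theorem \ref{barth}. Since $H^0(\overline V,\Omega^p)$ is a birational invariant, we may assume that $\overline V\smallsetminus V$ has simple normal crossings and that $\iota$ extends to $\overline V\to\overline X$.

\subsection{The pointwise constraint}

\begin{prop}\label{wedge}
Let $\omega\in H^0(\overline V,\Omega^p)$ with $0<p\leq\binom g2-2c$. At every point of $V$, we have
$$\omega\wedge\xi_v|_V=0\qquad\text{for all }v\in F\,.$$
\end{prop}

\begin{proof}
Give $V$ a complete metric of finite volume which is of Poincar\'e type along $\overline V\smallsetminus V$. The form $\omega$ is bounded for this metric. By the Schwarz lemma, so are the pullbacks of bounded forms on $X$. Lemma \ref{stokes} therefore allows us to replace $\kappa$ by $\lambda_g$ in the integrals over $V$ below.

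The Gysin images
$$a=\iota_*[\omega]\,,\qquad b=\iota_*[\,i^{p^2}\omega\wedge\overline\omega\,]$$
are pure. For every invariant form $Q$, we have $\int_V\lambda_g\wedge\omega\wedge Q=0$ for reasons of type. So $\taut(a)=0$. By the self-intersection formula, $a\cdot\overline a$ is a nonzero constant multiple of $b\cdot[V]$. Proposition \ref{pure} gives
$$\taut(b)\cdot\taut([V])=0\,.$$
For $k=\binom g2-2c-p$, we deduce
$$\int_Vi^{p^2}\omega\wedge\overline\omega\wedge\lambda_g\wedge\taut([V])\wedge\lambda_1^k=0\,.$$

By Theorem \ref{pos}, the form $\lambda_g\big(\taut([V])-t\lambda_1^c\big)\lambda_1^k$ is a nonnegative combination of Schubert forms for some $t>0$. Its product with $i^{p^2}\omega\wedge\overline\omega$ is nonnegative by Lemma \ref{kin}. Hence
$$\int_Vi^{p^2}\omega\wedge\overline\omega\wedge\lambda_g\wedge\lambda_1^{c+k}\leq0\,.$$
By \eqref{top}, the integrand is a positive multiple of $\int|\omega\wedge\xi_v|^2\,dv$ times the volume form, where norms and volume are taken on $V$ for the K\"ahler form $\lambda_1$. The result follows.
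\end{proof}

\subsection{Proof of Theorem \ref{barth}}
Write $g=7p+r$ with $r\geq0$. We have
$$2\binom{g-2p}2+p-\binom g2=\binom p2+\binom r2+3pr\geq0\,.$$
Together with $2c+p\leq\binom g2$, this gives $c\leq\binom{g-2p}2$.

Let $s=2p+1$, and let $Z\subset\LG_g$ be the locus of Lagrangians which contain a fixed isotropic subspace $F_0$ of dimension $s$. Then $Z\cong\LG_{g-s}$ has dimension $\binom{g-2p}2$, so $\codim Z\leq\dim V$. The conormal space of $Z$ at $F$ is $F_0\cdot F\subset\Sym^2F$.

The subvariety $V$ is Hodge generic by Lemma \ref{generic}. By Proposition \ref{trans}, the form $[Z]$ is nonzero on a nonempty analytic open subset of $V$. At each point of this subset, Lemma \ref{kin} provides a basis $e_1,\ldots,e_g$ of $F$ for which the covectors
$$e_ie_j\,,\qquad 1\leq i\leq s\,,\quad i\leq j\leq g\,,$$
are independent on $V$. Complete them to a basis of the cotangent space of $V$, and expand $\omega\in H^0(\overline V,\Omega^p)$ in monomials.

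By Proposition \ref{wedge}, we have $\omega\wedge\xi_{e_i}=0$ for $1\leq i\leq s$. So every monomial occurring in $\omega$ has, for each $i\leq s$, a factor among $e_ie_1,\ldots,e_ie_g$. One factor can serve for at most two values of $i$. Since a monomial has $p$ factors and $2p<s$, no monomial occurs. Thus $\omega$ vanishes on a nonempty open set, and $\omega=0$. \qed

\end{document}
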